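\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\sw}{\mathsf{w}}
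\newcommand{\sd}{\mathsf{d}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Lo}{\mathrm{Lo}}
\newcommand{\Hi}{\mathrm{Hi}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\Real}{\operatorname{Re}}

\begin{document}
\title{Nonlinear Inviscid Damping near\\Non-monotone Shear Flows in a Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove nonlinear inviscid damping and vorticity depletion for the two-dimensional Euler equations in a finite periodic channel, near spectrally stable shear flows that have one nondegenerate critical point and are linear near the walls. The perturbations are small in a Gevrey class, their vorticity is supported away from the walls, and no symmetry is imposed. The proof treats the filaments at the critical line as a self-similar spiral. It uses the adapted coordinates and the Fredholm decomposition of Choi's construction of asymmetric spirals \cite{Cho25}.
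\end{abstract}

\section{Introduction}
We consider the 2-D incompressible Euler equations in a channel $\T\times I$ with impermeable walls, where $\T=\R/2\pi\Z$ and $I$ is a compact interval. Write $\avg f$ for the average of $f$ in $x$, and $f_{\neq}=f-\avg f$. The velocity splits as $u=(U+\psi_y,-\psi_x)$ with $U=\avg{u_1}$, and the vorticity $\omega=\del_yu_1-\del_xu_2$ satisfies
\begin{equation}\label{euler}
\left\vert\begin{array}{rcl}
\del_t\omega+(U+\psi_y)\omega_x-\psi_x\omega_y&=&0,\\
\del_tU&=&\avg{\psi_x\omega},\\
\Delta\psi=\omega_{\neq},\quad\psi|_{\T\times\del I}&=&0.
\end{array}\right.
\end{equation}
Every shear flow $(\bar U(y),0)$ is steady. It stretches a perturbation of the vorticity into thin filaments, and the velocity induced by these filaments decays. This effect is called \emph{inviscid damping}.

Bedrossian and Masmoudi \cite{BM15} proved nonlinear inviscid damping near the Couette flow on $\T\times\R$ for Gevrey perturbations. High regularity is needed, as shown by Lin--Zeng \cite{LZ11} and Deng--Masmoudi \cite{DM23}. Ionescu and Jia treated the Couette flow in a channel \cite{IJ20} and the point vortex \cite{IJ22}. More recently, He, Iyer and Zhao \cite{HIZ26} considered perturbations of the Couette flow that reach the boundary, and Guo and Luo \cite{GL26} considered bounded vorticity in the non-periodic channel.

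\subsection{Shear flows with a critical point and main result}
For general profiles, the nonlinear theory is due to Ionescu--Jia and Masmoudi--Zhao. We recall it in rough form.

\begin{theorem}[\cite{IJ23,MZ24}]
Let $\bar U$ be a strictly monotone Gevrey profile, linear near the walls, whose linearized operator has no eigenvalues. Small Gevrey perturbations with vorticity supported away from the walls converge to a nearby shear flow. The two components of the velocity converge at the rates $t^{-1}$ and $t^{-2}$.
\end{theorem}

A jet is not monotone, and the shear vanishes along its axis. Bouchet and Morita \cite{BoM10} predicted that damping survives, because the vorticity perturbation is expelled from the critical line. This \emph{vorticity depletion} was proved for the linearized equations by Wei, Zhang and Zhao \cite{WZZ19,WZZ20}. Finer linear estimates are due to Ionescu--Iyer--Jia \cite{IIJ22} and Beekie--Chen--Jia \cite{BCJ26}. The nonlinear problem is recorded as open in \cite{HIZ26}.

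We make the following assumptions on $\bar U$.
\begin{itemize}
\item[(A)] $\bar U'$ has exactly one zero $y_0$. It lies in the interior of $I$, and $\bar U''(y_0)\ne0$.
\item[(B)] $\bar U''$ vanishes near $\del I$.
\item[(C)] For each integer $k\ge1$ and each $c\ne\bar U(y_0)$ with $\Imag c\ge0$, the Rayleigh equation
\begin{equation}\label{rayleigh}
\varphi''-k^2\varphi=\frac{\bar U''}{\bar U-c}\,\varphi
\end{equation}
has no nonzero solution in $H^1_0(I)$. For real $c$, the quotient is the distributional limit from $\Imag c>0$.
\end{itemize}
Let $\norm f_{s,R}=\sup_\gamma R^{|\gamma|}|\gamma|!^{-s}\norm{\del^\gamma f}_{L^\infty}$. The Gevrey class $G^s$ consists of the functions for which this is finite for some $R>0$.

\begin{mainthm}
There is an absolute constant $s_*>1$ with the following property. Let $1<s<s_*$, and let $\bar U\in G^s(I)$ satisfy (A), (B) and (C). Given $R>0$, $\epsilon'>0$ and a compact set $K$ in the interior of $I$, there is $\epsilon>0$ such that whenever
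\[
\norm{u(0)-(\bar U,0)}_{s,R}\le\epsilon,\qquad \operatorname{supp}(\omega(0)-\bar U')\subset\T\times K,
\]
there are $U_\infty\in C^1(I)$, $F_\infty\in C(\T\times I)$ and $y_\infty\in I$ for which the solution of \eqref{euler} satisfies the following for all $t\ge0$. Here $d_t(y)=|y-y_\infty|+(1+t)^{-1/2}$.
\begin{itemize}
\item (damping) $|u_1-U_\infty|\le\epsilon'(1+t)^{-1}$ and $|u_2|\le\epsilon'(1+t)^{-2}d_t^{-1/3}$.
\item (depletion) $|\omega-\avg\omega|\le\epsilon'd_t^{7/4}$.
\item (scattering) $|\omega(t,x+tU_\infty(y),y)-F_\infty(x,y)|\le\epsilon'(1+t)^{-1/12}$.
\end{itemize}
Moreover, $\avg{F_\infty}=U_\infty'$, $|y_\infty-y_0|\le\epsilon'$, and $\omega(t)\rightharpoonup U_\infty'$ weakly in $L^2$.
\end{mainthm}

\noindent\textit{Remark 1}. In $L^2$, the two components of $u-(U_\infty,0)$ decay like $t^{-1}$ and $t^{-2}$, as in the monotone case. On the critical line the non-shear vorticity decays like $t^{-7/8}$. The exponents $1/3$, $7/4$ and $1/12$ are not optimized.

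\smallskip
\noindent\textit{Remark 2}. The profile need not be symmetric, convex or close to a model flow, and the aspect ratio of the channel is arbitrary. Assumption (C) excludes unstable and embedded modes. Lemma~\ref{lem:example} verifies it for the Poiseuille flow with its curvature switched off in thin layers at the walls.

\smallskip
\noindent\textit{Remark 3}. The proof gives $s_*=1+10^{-15}$, far from the index $2$ of the monotone theory. The theorem does not cover two different critical values, as in the Kolmogorov flow, or curvature at the walls, as in the exact Poiseuille flow.

\subsection{Self-similar spirals and the critical line}
The monotone theory controls the profile $\omega(t,x+tU,y)$ in a Gevrey class. At a critical point one cannot expect such control. The linearized vorticity contains two phases, $x-t\bar U(y)$ and $x-t\bar U(y_0)$, and the amplitude of the second decays only polynomially. The same obstruction for vortices is explained in \cite{IJ21}.

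Near the critical line $\bar U\approx y^2$ is scale invariant, and the filaments follow the curves $x-ty^2=\text{const}$. These are the analogues in a channel of algebraic spirals. We take two ideas from Choi's construction of such spirals \cite{Cho25}, which builds on Elling \cite{Ell13,Ell16} and Shao--Wei--Zhang \cite{SWZ25}.

\subsubsection*{Adapted coordinates}
Elling uses the angle $\beta$ swept along the spiral as a coordinate. Here $\beta\approx ty^2$. The vector field $Z=t\del_t$, taken at fixed $\beta$, annihilates \emph{both} phases, so we measure Gevrey regularity with $Z$ and $\del_x$. Commuting with a scaling field goes back to Klainerman \cite{Kla85}. Adapting the coordinate to the mean flow is an idea of \cite{BM15}, and a decreasing Gevrey radius is classical \cite{LO97}.

\subsubsection*{A main part and a compact remainder}
The linearized operator contains a term that does not decay as $\beta\to\infty$. Choi moves it into the main part. The remainder is then compact, and the Fredholm alternative reduces invertibility to uniqueness for an ODE. We do the same with the potential $2/y^2$. A similar absorption appears in \cite{IJ21}, and compactness proofs of the limiting absorption principle in \cite{WZZ19}.

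\subsubsection*{Echoes and depletion}
Two more ingredients are needed. First, we use no frequency-dependent weight for the echoes. The shrinking Gevrey radius acts as a damping, and we estimate the stream function by the damped linear flow, with the nonlinearity written as a Reynolds stress. Second, depletion follows from an explicit Mellin multiplier that conjugates the model at the critical line to free transport. It plays the role of the wave operators in \cite{WZZ20}.

\section{Adapted Coordinates}\label{sec:coord}
By the symmetries of \eqref{euler}, we may assume $y_0=0$, $\bar U(0)=0$ and $\bar U''(0)=2$. Then $\bar\eta(y)=\operatorname{sgn}(y)\bar U(y)^{1/2}$ is a $G^s$ diffeomorphism of $I$ onto an interval $J$, with inverse $\bar y$. We write $\del=\del_\eta$, and regard $\bar A=\bar\eta'$ and $\bar a=\bar U''/\bar A$ as functions of $\eta\in J$. Thus
\[
\bar A(0)=1,\qquad\bar a=\del(2\eta\bar A),\qquad\bar a(0)=2.
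\]
Fix intervals $K_0\Subset K_1\Subset K_2\Subset\operatorname{int}I$ such that $K$ and $\operatorname{supp}\bar U''$ lie in the interior of $K_0$. We call $\bar\eta(K_1)$ the \emph{bulk}. Fix the following $G^s$ functions.
\begin{itemize}
\item $\chi_o(\eta)$ is supported in the bulk and equals $1$ near $\bar\eta(K_0)$.
\item $\zeta(\eta)$ equals $\eta$ in the bulk and vanishes on $\del J$.
\item $\chi(\beta)\in[0,1]$ is $0$ for $\beta\le1$ and $1$ for $\beta\ge2$. We put $\chi_i(\beta)=\chi(2\beta)$.
\end{itemize}

\begin{lemma}\label{lem:local}
As long as $\nabla\omega$ is supported away from the walls, $u$ is $G^s$ in $(t,x,y)$. For each fixed $T$, as $\epsilon\to0$, $u$ stays bounded in $G^s([0,T]\times\T\times I)$ and tends to $(\bar U,0)$ in $C^\infty$.
\end{lemma}
\begin{proof}
Global smoothness and continuous dependence in $C^\infty$ are classical. Let $E_m=\norm{\nabla^m\omega}_{L^2}$. Odd reflection of $\omega_{\neq}$ gives $\norm{\nabla^ju}_{L^2}\lesssim E_{j-1}$, so for $m\ge5$,
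\[
\dot E_m\lesssim mE_m+\sum_{j=2}^m\binom mj\min\{E_{j+1}E_{m-j+1},\,E_{j-1}E_{m-j+3}\}.
\]
Induction gives $E_m\le C(Le^{Lt})^{(m-4)_+}m!^s$ on $[0,T]$ for large $L$. A second induction, on $j$, using the equation, bounds $\norm{\del_t^j\nabla^mu}_{H^2}$ by $CL_1^jL_2^m(j+m)!^s(j+1)^{-2}(m+1)^{-2}$ with $L_1\gg L_2$.
\end{proof}

The position, speed and curvature of the final jet are not known in advance. For small $\sP=(y_*,c_*,\varsigma)$, we replace $u$ by the solution
\[
e^{-\varsigma}\big(u(e^{-\varsigma}t,\;x+c_*e^{-\varsigma}t,\;y+y_*)-(c_*,0)\big)
\]
on $\T\times(I-y_*)$, and keep the notation $u,\omega,U,\psi$. We say that $\sP$ is \emph{adapted to $T_*$} if
\begin{equation}\label{adapted}
U(T_*,0)=U_y(T_*,0)=0,\qquad U_{yy}(T_*,0)=2.
\end{equation}
Suppose that $\nabla\omega$ is supported in $\T\times K_0$ for $t\le T_*$. Then $U$ does not depend on $t$ outside $K_0$.

Let $T_0$ be large. With a fixed $G^s$ partition of unity, choose $\eta(T_0,y)$ equal to $\bar\eta(y)$ near $0$, to $\operatorname{sgn}(y)U^{1/2}$ on $K_2\setminus K_0$, and to $\bar\eta(y+y_*)$ near the walls. For $t\ge T_0$, define $\eta(t,y)$ by
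\begin{equation}\label{etadef}
t\del_t(\eta^2)=\chi(\beta)H/t,\qquad\beta=t\eta^2,\qquad H=\mathbf 1_{K_2}(y)\,t\,(U-\eta^2).
\end{equation}
Outside $K_0$ we have $H=0$, and $\eta$ does not depend on $t$. Where $\beta\le1$, we have $\eta=\bar\eta(y)$. The class $G^s$ is stable under composition, inversion and flows \cite{Kom79,Kom80}. So $\eta$ is $G^s$, and it is a $G^s$ coordinate with values in $J$ as long as $A:=\del_y\eta>0$.

\subsection{The equations in adapted coordinates}
From now on the independent variables are $(t,x,\eta)$. Put
\[
D=\zeta\del,\qquad Z=t\del_t-\tfrac12D,\qquad Y=\tfrac12D+\beta\del_x,\qquad\xi=t^{1/2}\eta,\qquad\ell=(\eta^2+1/t)^{1/2}.
\]
The field $Z$ is tangent to the walls and commutes with $t\del_t$, $D$ and $\del_x$. In the bulk, it is $t\del_t$ at fixed $\xi$. We call $B=\{\beta\le1\}$ the \emph{core} and $O=\{\beta\ge\frac12\}$ the \emph{outer region}. The unknowns are $A$, $H$ and
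\[
\Psi=t^2\psi,\qquad w=\omega-2y-\bar g(\eta),\qquad\text{where }\bar g=\bar U'(\bar y)-2\bar y.
\]
Note that $\bar g'=O(\eta)$ and $w_{\neq}=\omega_{\neq}$, and that $w=\omega-\bar U'(y)$ in the core. Also put
\[
h=\chi H/\beta,\qquad V=A\del\Psi,\qquad\Phi=\frac{Y\Psi}{t\eta}.
\]
By \eqref{etadef}, $t\del_t$ at fixed $y$ becomes $t\del_t+\frac12hD$. Hence \eqref{euler} gives
\begin{align}
(t\del_t+\tfrac12hD)H&=(1-\chi)H+\avg{\Psi_xw},\label{eqH}\\
(t\del_t+\tfrac12hD)A&=\tfrac12A(h+Dh),\label{eqA}\\
\Delta_A\Psi:=\del(A\del\Psi)+A^{-1}\Psi_{xx}&=t^2w_{\neq}/A.\label{eqPsi}
\end{align}
Where $\chi_o\ne1$ we have $\nabla\omega=0$, so we may insert $\chi_o$ in front of the terms containing $\psi$. In $O$ we substitute $\eta\del=2Y-2\beta\del_x$ and obtain
\begin{equation}\label{eqw}
(t\del_t+\beta\del_x+b_1Y+b_2\del_x)w=\chi_o(2+A\bar g')\,t^{-1}\Psi_x-\tfrac12hD\bar g,
\end{equation}
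\[
b_1=h-\frac{2\chi_oA\Psi_x}{t\eta},\qquad b_2=(1-\chi)H+2\chi_oA\Phi.
\]
In $B$, with $\bv=(v_1,v_2,H)$, $v_1=t^{-1/2}\Psi_x$ and $v_2=t^{-1}\del\Psi$, we have instead
\begin{gather}
(Z+\tfrac12\xi\del_\xi+\xi^2\del_x)w+(H+\bar Av_2)w_x-\bar Av_1\del_\xi w=t^{-1/2}\bar A\bar a\,v_1,\label{corew}\\
\del_\xi v_1=\del_xv_2,\qquad\bar A\del_\xi(\bar Av_2)=t^{1/2}w_{\neq}-t^{-1}\del_xv_1,\qquad\bar A\del_\xi H=t^{1/2}\avg w.\label{corev}
\end{gather}

\subsection{The linearized operator}
We also need the equation for $\Psi$. The nonlinearity is a Reynolds stress:
\[
\psi_y\Delta\psi_x-\psi_x\Delta\psi_y=\del_x\del_y(\psi_y^2-\psi_x^2)+(\del_x^2-\del_y^2)(\psi_x\psi_y).
\]
Multiply the nonzero modes of \eqref{euler} by $t^2/A$. Use $U=\eta^2+H/t$ in the bulk, $DA=2t\del_tA-2ZA$, and
\[
H\Delta_A\Psi_x-\del(A\del H)\Psi_x=\Delta_A(H\Psi_x)-2\del(A\,\del H\,\Psi_x).
\]
The result is
\begin{equation}\label{stream}
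\Delta_A(\del_t-2t^{-1})\Psi+\eta^2\Delta_A\Psi_x-a\Psi_x=\cF,\qquad a=\chi_o(2A-4ZA),
\end{equation}
where
\begin{equation}\label{Fdef}
\begin{split}
\cF={}&-t^{-1}\Delta_A(\tfrac12hD\Psi+H\Psi_x)+2t^{-1}\del(A\,\del H\,\Psi_x)+4\chi_o(t\del_tA)\Psi_x\\
&-t^{-2}\chi_o\Big(\del\del_x(V^2-\Psi_x^2)+A^{-1}\del_x^2(V\Psi_x)-\del\big(A\del(V\Psi_x)\big)\Big)_{\neq}.
\end{split}
\end{equation}
When $A=\bar A$ we have $a=\bar a$. A Laplace transform in $t$ and a Fourier transform in $x$ lead to the Rayleigh operator
\begin{equation}\label{Rdef}
\cR_{k,c}\varphi=\del(\bar A\del\varphi)-k^2\bar A^{-1}\varphi-\bar a\mu_c\varphi,\qquad\mu_c=(\eta^2-c)^{-1}.
\end{equation}

\subsection{Organization of the paper}
Section~\ref{sec:spaces} defines a norm $\cN$ of $(w,\Psi,H,A-\bar A)$ on the time interval $[T_0,T_*]$. The Main Theorem follows from the next result.

\begin{theorem}\label{thm:boot}
Let $T_0$ be large, let $\eps$ be small depending on $T_0$, and let $\epsilon$ be small depending on $T_0$ and $\eps$. Suppose that $\sP$ is adapted to $T_*\ge4T_0$, that $\nabla\omega$ is supported in $\T\times K_0$ and $A>0$ up to time $T_*$, and that $|\sP|+\cN\le\eps$. Then $|\sP|+\cN\le\eps/2$.
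\end{theorem}

Section~\ref{sec:linear} inverts $\cR_{k,c}$ and studies the model at the critical line. Section~\ref{subsec:nonlinear} proves Theorem~\ref{thm:boot}. Section~\ref{subsec:recover} returns to the original variables.

\section{Function Spaces}\label{sec:spaces}
Set
\[
\theta=10^{-5},\qquad\delta=\theta^3,\qquad s_*=\sigma=1+\delta,\qquad\varrho=\eps^2+\eps T_0^{-\delta}.
\]
Two small numbers $\kappa$ and $\lambda$ are chosen before $T_0$. Constants written $C_0$ depend only on $\bar U$, $K$ and $s$. Those written $C$ or implicit in $\lesssim$ may also depend on $\kappa$ and $\lambda$, but not on $T_0$, $T_*$ or $\eps$. To bound $\cN$ by $\eps/4$, it therefore suffices to show $\cN\lesssim\varrho$.

Let $\Gamma^\alpha=Z^{\alpha_1}\del_x^{\alpha_2}$ and $n=|\alpha|+1$. Define
\[
e_N(t)=\frac{\lambda^N}{N!^\sigma}\exp\big((N+1)t^{-\delta}\big),\qquad\text{so that}\quad t\del_te_{|\alpha|}=-\delta nt^{-\delta}e_{|\alpha|}.
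\]
A \emph{weight} is a function $n^pt^q\ell^\gamma$, or a sum of such functions. A \emph{window} is an interval $[T/2,T]\subset[T_0,T_*]$. We use three norms.
\begin{itemize}
\item The \emph{high norm} $\norm f_\fw$ is the supremum, over $\alpha$ and over windows, of the norm of $e_{|\alpha|}\Gamma^\alpha f/\fw$ in $L^2(\ell^{-1}dx\,d\eta\,dt/t)$. We use the same notation for a family $(f_\alpha)$ in place of $(\Gamma^\alpha f)$.
\item The \emph{low norm}, for weights independent of $n$, is
\[
[f]_\fv=\sup_\alpha\;n^{10}\,\frac{(2^{-\delta/2}\lambda)^{|\alpha|}}{|\alpha|!^\sigma}\,\norm{\Gamma^\alpha f/\fv}_{L^\infty}.
\]
\item The \emph{core norm} $\inn f_\fw$ is the supremum, over $m\ge0$, $\alpha$ and windows, of the norm of $\kappa^me_{m+|\alpha|}\del_\xi^m\Gamma^\alpha f/\fw$ in $L^2(B;dx\,d\xi\,dt/t)$. Here $n=m+|\alpha|+1$. We write $\inn f^{\le j}_\fw$ when only $m\le j$ is allowed.
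\end{itemize}
A superscript $O$ or $B$ restricts a norm to that region. We often use $t^{-1/2}\le\ell\lesssim1$.

With $A'=A-\bar A$, the quantity $\cN$ is the sum of the following norms:
\begin{gather}
\norm w_{t^\delta\ell^{7/4}},\qquad\norm{Yw}^O_{n^\sigma t^\delta\ell^{7/4}},\qquad\inn w_{t^{-7/8}},\qquad\norm{\Psi_x}_{(nt)^\theta\ell^{-1/4}},\label{N1}\\
\norm H_{t^{2\theta}\ell^{3/4}},\qquad\norm{\del H}_{n^{\theta+\delta}t^{2\theta}\ell^{-1/4}},\qquad[H]_{t^{2\theta}\ell^{3/4}},\qquad[\del H]_{t^{2\theta}\ell^{-1/4}},\label{N2}\\
\norm{A'}_{t^\delta\ell^{2/3}},\quad\norm{ZA'}_{n^{\theta+2\delta}t^\delta\ell^{2/3}},\quad\norm{\del A'}_{n^{\theta+2\delta}t^\delta\ell^{-1/3}},\quad[A']_{\ell^{2/3}},\quad[\del A']_{\ell^{-1/3}},\label{N3}\\
[w]_{\ell^{7/4}},\quad[Yw]^O_{\ell^{5/3}},\quad[\Psi_x]_{\ell^{-1/3}},\quad[\del\Psi_x]_{t\ell^{2/3}},\quad[\Phi]_{t^{-1/12}\ell^{1/2}}.\label{N4}
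\end{gather}
Since $s<\sigma$, Lemma~\ref{lem:local} shows that these norms are finite, whatever power of $n$ is put in the weight, and that they depend continuously on $(T_*,\sP)$. This justifies the absorption arguments below.

\subsection{Product properties}
Split Leibniz's formula as $\Gamma^\alpha(fg)=\Lo(f,g)+\Hi(f,g)$, where $\Lo(f,g)$ collects the terms with at most $|\alpha|/2$ derivatives on $f$. We call $\mathsf c$ a \emph{background factor} of size $\fv$ if $|\Gamma^\alpha\mathsf c|\le C_0^{|\alpha|+1}|\alpha|!^\sigma\fv$. Examples are fixed $G^s$ functions of $\eta$, our cutoffs, and powers of $t$ and $\eta$ (negative powers of $\eta$ only in $O$).

\begin{lemma}\label{lem:prod}
\begin{itemize}
\item[(a)] $\norm{(Zf,f_x)}_{n^\sigma\fw}\lesssim\norm f_\fw$.
\item[(b)] $\norm{\Lo(f,g)}_{\fv\fw}+\norm{\Hi(g,f)}_{\fv\fw}+\norm{\Lo(f,g)-f\Gamma^\alpha g}_{n^{-\delta}\fv\fw}\lesssim[f]_\fv\norm g_\fw$. On the left, $f$ may be replaced by $\Gamma^{\alpha'}f$ with $|\alpha'|\le3$.
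\item[(c)] $[fg]_{\fv\fv'}\lesssim[f]_\fv[g]_{\fv'}$.
\item[(d)] If $\mathsf c$ is a background factor of size $\fv$, then $\norm{\Gamma^\alpha(\mathsf cf)-\mathsf c\Gamma^\alpha f}_{\fv\fw}\le C_0\lambda\norm f_\fw$. Likewise $\Gamma^\alpha\del f-\del\Gamma^\alpha f$ is $O(C_0\lambda)$ relative to the family $(\del\Gamma^\alpha f)$.
\item[(e)] If $\fv\lesssim\fv'$, then for any fixed $p$ and $\alpha'$,
\[
[\Gamma^{\alpha'}f]_{\sqrt{\fv\fv'}}\lesssim\norm f_{n^p\fv}+\norm{\del f}_{n^p\fv'/\ell}.
\]
In the part of $O$ inside the bulk, with $\fv=\fv'$, the last term may be replaced by $\norm{Yf}_{n^p\fv}$.
\end{itemize}
Parts (a)--(d) also hold for the core norm, with the fields $Z,\del_x,\kappa\del_\xi$. The core norm $\inn f_{n^p\fv}$ controls the corresponding low norm of any fixed derivative of $f$.
\end{lemma}
\begin{proof}
Part (a) follows from $e_N/e_{N+1}\le(N+1)^\sigma/\lambda$. Let $N=|\alpha|$. The terms with $j$ derivatives on $f$ have total coefficient $\binom Nj$, and
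\[
e_N\binom Nj=\binom Nj^{-\delta}e_{N-j}\frac{(\lambda e^{t^{-\delta}})^j}{j!^\sigma},\qquad\binom Nj\ge\frac Nj2^{j-1}\quad(1\le j\le N/2).
\]
For large $T_0$ we have $e^{t^{-\delta}}\le2^{\delta/4}$, so the sum over $j\le N/2$ converges geometrically. This gives (b). In (c), the factor $n^{10}$ makes the sum converge. In (d), the $j$-th term is $O((C_0\lambda)^j)$. For the last claim in (d), use $Z^N\del=\sum_j\binom Nj\zeta_j\,\del Z^{N-j}$, where $\zeta_j=2^{-j}(\zeta'-D)^j1$ and its first two derivatives are $O(C_0^{j+1}j!^\sigma)$.

For (e), apply the one-dimensional Sobolev inequality along $Z$, along $\del_x$, and along $\del$ on intervals of length comparable to $\ell\fv/\fv'$ (or along $Y$, on which $\log|\eta|$ varies by $1$). Powers of $n$ are absorbed by the smaller radius. The core is treated in the same way.
\end{proof}

These proofs use only Leibniz's rule and the triangle inequality. They remain valid on a single time interval, and for other spatial norms on which the low factor is a bounded multiplier.

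From $A^{-1}-\bar A^{-1}=-\bar A^{-2}A'-\bar A^{-1}A'(A^{-1}-\bar A^{-1})$, we see that $A^{-1}-\bar A^{-1}$ obeys the same bounds as $A'$. So does any polynomial in $A^{\pm1}$ with background coefficients, minus its value at $\bar A$.

\subsection{Transport estimate}
\begin{lemma}\label{lem:transport}
Let $\fu=n^pt^q\ell^\gamma$ with $q\ge0$, let $\mathsf v$ be $0$ or $1-\chi$, and suppose
\[
(t\del_t+\beta\del_x+b_1Y+b_2\del_x-\mathsf v)f=F.
\]
Suppose that $f_x$ and $b_1$ vanish outside the bulk, and that either $f$ or $(b_1,b_2)$ is supported in $O$. Assume that
\[
[(b_1,b_2)]^O_{t^{-1/12}}+\norm{t^{1/12}Yb_1}_{L^\infty(O)}+\norm{(Yf,f_x)}^O_{n^\sigma t^\delta\fu}\lesssim\eps.
\]
Assume also that $\norm f^B_{nt^{-\delta}\fu}\lesssim\varrho$, that $F$, $\Hi(b_1,Yf)$ and $\Hi(b_2,f_x)$ are $O(\varrho)$ for the weight $nt^{-\delta}\fu$, and that $e_{|\alpha|}\Gamma^\alpha f/\fu$ is $O(\varrho)$ in $L^2(\ell^{-1}dx\,d\eta)$ at $t=T_0$. Then
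\[
\norm f_{t^\delta\fu}+\norm{Yf}_{n^\sigma t^\delta\fu}+\norm f_{n\fu}+\norm{Yf}_{n^3\fu}\lesssim\varrho.
\]
\end{lemma}
\begin{proof}
Choose $\mathfrak l=|\eta|^{\gamma+1/2}\upsilon(\beta)\sim\ell^{\gamma+1/2}$, where $\mathfrak l$ is independent of $\eta$ in $B$, $\beta\upsilon'=\upsilon$ on $[1,2]$, and $\upsilon$ is constant for $\beta\ge2$. Then $\mathsf v-t\del_t\log\mathfrak l\le C\mathbf 1_B$. Let $X=n^{-p}e_{|\alpha|}\norm{\Gamma^\alpha f/\mathfrak l}_{L^2(dx\,d\eta)}$.

The drift and its divergence contribute $O(\eps t^{-1/12})X^2$. By Lemma~\ref{lem:prod}(b), the remaining parts of $\Lo(b_1,Yf)$ and $\Lo(b_2,f_x)$ are $O(\eps^2)$ for the weight $nt^{-\delta}\fu$. The derivative of $e_{|\alpha|}$ supplies damping, and Cauchy--Schwarz gives
\[
t\del_tX^2+\delta nt^{-\delta}X^2\lesssim nt^{2q-\delta}\phi(t)^2,
\]
where $\phi$ is $O(\varrho)$ in $L^2(dt/t)$ on every window. Integrating,
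\[
X(t)^2+\int_{T_0}^tn\tau^{-\delta}X^2\,\frac{d\tau}\tau\lesssim\varrho^2nt^{2q}.
\]
This proves both bounds for $f$. Those for $Yf$ follow from $Yf=F+\mathsf vf-Zf-b_1Yf-b_2f_x$.
\end{proof}

\section{Invertibility of the Linearized Operator}\label{sec:linear}
For $k\ge1$ and $\Imag c>0$, put
\[
d=\min\{|c|^{1/2},1\},\qquad\ell_c=(\eta^2+d^2)^{1/2},\qquad\varkappa=(k^2+\ell_c^{-2})^{1/2},\qquad\Xi=|c|/\Imag c.
\]
Let $1/\varkappa(0)\le d'\le2$ and $\sw=(\eta^2+d'^2)^{1/8}$. Define
\[
\norm\varphi_1=\norm{\sw^{-1}(\varphi,\varkappa^{-1}\del\varphi)}_{L^2(J)},\qquad
\norm G_{-1}=\inf\{\norm{\sw^{-1}(g_0,g_1)}_{L^2(J)}:G=\varkappa^2g_0+\del(\varkappa g_1)\}.
\]
The main result of this section is uniform in all the parameters.

\begin{theorem}\label{thm:lap}
The operator $\cR_{k,c}:H^1_0(J)\to H^{-1}(J)$ is invertible, and $\norm\varphi_1\le C_0\norm{\cR_{k,c}\varphi}_{-1}$. Moreover,
\begin{equation}\label{mult}
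\norm{\mu_cf}_{-1}\le C_0\min\Big\{\Big\lVert\sw^{-1}\Big(f,\frac{\del f}{k+1/|\eta|}\Big)\Big\rVert_{L^2},\ \Xi^{1/2}\norm{\sw^{-1}f}_{L^2}\Big\}.
\end{equation}
\end{theorem}

\subsection{Uniqueness for the limiting equations}
We start with an observation on Rayleigh equations with real $c$. Suppose that an $H^1$ solution vanishes at a simple zero $y_c$ of $\bar U-c$, and that the potential is nonnegative between $y_c$ and a wall. By Hardy's inequality, the solution is $H^2$ near $y_c$. The energy identity then shows that it vanishes between $y_c$ and the wall. Since $|\varphi(y)|/|y-y_c|$ is bounded by $\sup|\varphi'|$ on $[y_c,y]$, Gr\"onwall's inequality continues the zero solution across $y_c$, and across the other critical layer. Hence $\varphi\equiv0$. The same holds with the wall at infinity if $\varphi$ decays.

\begin{lemma}\label{lem:unique}
\textup{(a)} Let $k\ge0$, $|c|=1$ and $\Imag c\ge0$. If $\varphi\in H^1_{\rm loc}(\R)$ solves $\varphi''-k^2\varphi=2\mu_c\varphi$ and $(1+|\eta|)^{-1/4}\varphi\in L^2$, then $\varphi=0$.

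\noindent\textup{(b)} If $\varphi\in L^2$ solves $\cR_{k,0}\varphi=0$ on a component of $J\setminus\{0\}$ and vanishes at the wall, then $\varphi=0$.
\end{lemma}
\begin{proof}
(a) At infinity, solutions behave like $e^{\pm k\eta}$ if $k>0$, and like $\eta^2$ or $\eta^{-1}$ if $k=0$. So $\varphi$ decays, and we may multiply by $\bar\varphi$ and integrate. If $\Imag c>0$, take the imaginary part. If $c=-1$, take the real part. If $c=1$, the imaginary part gives $\varphi(\pm1)=0$, and the observation applies.

(b) The indicial roots at $0$ are $2$ and $-1$, so $f=\varphi/\eta^2$ is bounded. Since $\bar a=\del(2\eta\bar A)$, it solves $\del(\bar A\eta^4\del f)=k^2\eta^4f/\bar A$. Multiply by $\bar f$ and integrate.
\end{proof}

The observation also provides examples.

\begin{lemma}\label{lem:example}
Let $\vartheta\in G^s(\R)$ be nondecreasing, zero on $(-\infty,1]$, positive on $(1,\infty)$, and $1$ on $[2,\infty)$. On $I=[-1,1]$, let $\bar U(0)=\bar U'(0)=0$ and $\bar U''=2\vartheta((1-|y|)/\tau)$. For small $\tau>0$, (A), (B) and (C) hold.
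\end{lemma}
\begin{proof}
Only (C) needs proof. Let $c_\tau=\bar U(1-\tau)$. Since $\bar U''\ge0$, the argument for Lemma~\ref{lem:unique}(a) excludes nonreal $c$ and real $c<c_\tau$. For $c\ge c_\tau$, it suffices to show that $\int|\varphi'|^2+(1-W_\tau)|\varphi|^2$ is positive on $H^1_0\setminus\{0\}$, where $W_\tau=\bar U''/(c_\tau-\bar U)$.

We have $W_\tau\lesssim(1-|y|)^{-1}$, and $W_\tau\to W_0=2/(1-y^2)$ locally uniformly. By Hardy's inequality, the forms converge in norm on $H^1_0$. Since $1-y^2$ is a positive solution of $\varphi''+W_0\varphi=0$, the limit form is at least $\int|\varphi|^2$. It is a compact perturbation of the Dirichlet form, so it is coercive.
\end{proof}

\subsection{The Fredholm argument}
\begin{proof}[Proof of Theorem \ref{thm:lap}]
For small $c$, the potential $\bar a\mu_c$ is close to $2/\eta^2$ on the whole range $d\ll|\eta|\ll1$, so it is not uniformly compact. Following \cite{Cho25}, we put this part in the main operator. Write $\cR_{k,c}=\mathcal M-\mathcal K$ with
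\[
\mathcal M\varphi=\del(\bar A\del\varphi)-(k^2\bar A^{-1}+2\ell_c^{-2}+L_0)\varphi,\qquad\mathcal K=\bar a\mu_c-2\ell_c^{-2}-L_0,
\]
where $L_0$ is a large constant.

\textit{(i) The main part.} Let $\Upsilon=\varkappa^{-2}\sw^{-2}$. The factor $\varkappa^{-2}=\ell_c^2/(1+k^2\ell_c^2)$ is an increasing concave function of $\ell_c^2$. The factor $\sw^{-2}$ decreases with $|\eta|$, and $(\eta^2+d'^2)^{-1}\le\varkappa^2$. Therefore
\[
\tfrac12\Upsilon''/\Upsilon\le\ell_c^{-2}+\tfrac38\varkappa^2=\tfrac{11}8\ell_c^{-2}+\tfrac38k^2.
\]
Near $\eta=0$, where $\bar A$ is close to $1$, this is a fixed fraction of $2\ell_c^{-2}+k^2$. Away from $0$, $\Upsilon'/\Upsilon$ and $\Upsilon''/\Upsilon$ are bounded and are absorbed by $L_0$. Testing against $\Upsilon\bar\varphi$ gives $\norm\varphi_1\le C_0\norm{\mathcal M\varphi}_{-1}$.

\textit{(ii) The remainder.} Near the poles $\pm\sqrt c$ of $\mu_c$, we have $|\eta|\sim d$ and $\varkappa$ is essentially constant. Fix a small $\tau>0$. Cutting off the logarithm at each pole, we write $\mu_c=\del p+p_0$, where $p$ is supported within $\tau/\varkappa$ of the poles and
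\[
\norm p_{L^2}\le C_0d^{-1}(\tau/\varkappa)^{1/2},\qquad|p_0|\le C_0\varkappa/(\tau\ell_c).
\]
Now use $f\del p=\del(pf)-p\,\del f$, the Sobolev inequality on intervals of length $1/\varkappa$, and its dual form. This gives $\norm{f\del p}_{-1}\le C_0\tau^{1/2}\norm f_1$, and the first bound in \eqref{mult}. The second follows from the same dual inequality, since $\mu_c$ has $L^2$ norm $O(d^{-3/2}\Xi^{1/2})$ near the poles and is $O(\ell_c^{-2})$ elsewhere.

For $|\eta|\gg d$ we have $\mathcal K=O(d^2\eta^{-4}+|\eta|^{-1})$. Taking $\tau$ small, we deduce from (i) that for some $C_1$,
\begin{equation}\label{ehrling}
\norm\varphi_1\le C_1\norm{\cR_{k,c}\varphi}_{-1}+C_1\norm{\varphi/\sw}_{L^2(S)},
\end{equation}
where $S$ is the set on which $k\ell_c\le C_1$ and either $|\eta|\le C_1d$ or $|\eta|\ge1/C_1$.

\textit{(iii) Compactness.} Suppose $\norm{\varphi_j}_1=1$ and $\norm{\cR_{k_j,c_j}\varphi_j}_{-1}\to0$. By \eqref{ehrling}, a fixed part of the norm stays on $S$. We pass to a subsequence. The products $\mu_{c_j}\varphi_j$ converge as distributions, because the logarithms converge in $L^2_{\rm loc}$ and $\varphi_j$ converges weakly in $H^1_{\rm loc}$.

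If $c_j$ stays away from $0$, then $k_j$ is bounded, and there is a nonzero limit. This contradicts (C), or the invertibility of the Laplacian if $c_j\to\infty$.

If $c_j\to0$ and part of the norm stays on $|\eta|\ge1/C_1$, then $k_j$ is bounded, and the limit contradicts Lemma~\ref{lem:unique}(b).

In the remaining case $k_jd_j$ is bounded, so $d_j'\gtrsim d_j$. A normalized limit of $\varphi_j(d_j\,\cdot)$ contradicts Lemma~\ref{lem:unique}(a).

This proves the estimate. For fixed nonreal $c$, the operator $\mathcal M$ is invertible and $\mathcal K$ is compact. Invertibility follows from the Fredholm alternative.
\end{proof}

\subsection{The damped linear flow}
Fix $T\ge1$, $\sd>0$ and $\Theta\ge1$, and put $M=\Theta^{1/2}$. In this subsection $\ell=(\eta^2+1/T)^{1/2}$ and $\norm f_0=\norm{\ell^{-1/4}f}_{L^2(dx\,d\eta)}$. All functions have mean zero in $x$. We define a Hilbert norm, mode by mode, by
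\[
\norm f_X^2=\inf_{f=f_0+f_1}\Big\{M^2\norm{f_0}_0^2+\norm{f_1}_0^2+\Big\lVert\frac{\del f_1}{|k|+1/|\eta|}\Big\rVert_0^2\Big\}.
\]
Thus $\norm f_0\le C_0\norm f_X\le C_0M\norm f_0$. Multiplication by $\mathsf a(\eta)$ is bounded on $X$, with norm at most $C_0\norm{(\mathsf a,\eta\del\mathsf a)}_{L^\infty}$.

We use two kinds of source terms, which act on test functions in $H^2\cap H^1_0$:
\begin{align*}
\cE&=\del^2g_2+\del g_1+\del_x^2g_0,&\norm\cE_{\rm I}&=\norm{g_2}_X+\norm{(\ell^{2/3}g_1,g_0)}_0,\\
F&=\sum_{i+j\le2}\del^i\del_x^jF_{ij}+\del\del_xF_*,&\norm F_{\rm II}&=\sum_{i+j\le2}\norm{\ell^{-i-j}F_{ij}}_0+\norm{\ell^{-3/2}|\del_x|^{1/2}F_*}_0.
\end{align*}

\begin{prop}\label{prop:flow}
Let $\varphi$ vanish at the walls. Suppose that $\varphi$ and all the terms below vanish for $t\le T/4$, and that
\[
q=\Delta_{\bar A}\varphi+\cE,\qquad\del_tq+\eta^2q_x-\del_x(\bar a\varphi+g)=F,\qquad\del_tq=\cE'+F'.
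\]
If $\mathfrak m>0$ and $\mathfrak m'\le-\sd\,\mathfrak m$, then, with all norms taken in $L^2([T/4,T];\mathfrak m^2dt)$,
\[
\norm{\varphi_x}_X\le C_0\Big(\norm{\cE_x}_{\rm I}+\norm{g_x}_X+\Theta^4\Big\lVert\Big(1+\frac{|\del_x|}{T\sd}\Big)(F,F')\Big\rVert_{\rm II}+\frac1{\Theta\sd}\norm{\cE'_x}_{\rm I}\Big).
\]
\end{prop}
\begin{proof}
By conjugation it suffices to consider modes $k\ge1$.

\textit{(i) Resolvent bounds.} Apply Theorem~\ref{thm:lap} with $d'=T^{-1/2}+1/\varkappa(0)$. Then $\sw\gtrsim\ell^{1/4}$. The Sobolev inequality on $|\eta|\le1/\varkappa(0)$ gives $\norm\varphi_X\le C_0\norm\varphi_1$. To solve $\cR\varphi=\del^2g_2+G+\mu_cg$, write $\varphi=g_2/\bar A+\varphi_1$ with $\varphi_1\in H^1_0$. Using \eqref{mult}, we get
\begin{equation}\label{res0}
\norm{\cR^{-1}(\del^2g_2+G+\mu_cg)}_X\le C_0(1+\Xi^{1/2}/M)\norm{(g_2,g)}_X+C_0\norm G_{-1}.
\end{equation}
In a source $\cE$, we may replace $\ell^{2/3}g_1$ by $g_1$. Indeed, $\norm{g_1}_{L^1}\le C_0\norm{\ell^{2/3}g_1}_0$. So, for a cutoff $\phi$ near $0$, the function $\phi\int_0^\eta g_1$ is bounded in $X$ and can be added to $g_2$.

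Let $c=iz/k$ with $\Real z\ge\sd$, so that $\Xi\le|z|/\sd$. We have
\[
|\del^j\mu_c|\le C_0\Xi^{j+1}\ell_c^{-2-j},\qquad\ell^2/\ell_c^2\le C_0(1+k/(T\sd)),\qquad k/\varkappa\le(k\ell_c)^{1/2}.
\]
Moving $\mu_c$ inside the derivatives and applying \eqref{res0}, we find
\begin{align}
\norm{\cR^{-1}(\cE+\mu_cg)}_X&\le C_0(1+\Xi^{1/2}/M)(\norm\cE_{\rm I}+\norm g_X),\label{res1}\\
\norm{\cR^{-1}\mu_cF}_X&\le C_0(M+\Xi^{1/2})\,\Xi^3\,(1+k/(T\sd))\norm F_{\rm II}.\label{res2}
\end{align}
When $z=\Lambda:=\Theta\sd$, we have $\Xi=1$ and $|\del^j\mu_c|\le C_0|c|^{-1}\ell_c^{-j}$. Hence
\begin{equation}\label{res3}
\norm{\cR^{-1}\mu_c\cE'}_X\le C_0(k/\Lambda)\norm{\cE'}_{\rm I}.
\end{equation}

\textit{(ii) Two representations.} Fix $T'<T$, cut off smoothly after $T'$, and take the Laplace transform. Then
\[
\cR_{k,c}\hat\varphi=-\hat\cE+\mu_c\hat g+(ik)^{-1}\mu_c\hat F,\qquad c=iz/k.
\]
The same identity holds with $c=i\Lambda/k$, if $\hat F$ is replaced by $\hat F+(\Lambda-z)\hat q$. Let $\pi(z)=\Lambda^4/(\Lambda+z)^4$. Use the first formula for $\pi\hat\varphi$ and the second for $(1-\pi)\hat\varphi$.

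The factor $\pi$ turns the constants in \eqref{res1} and \eqref{res2} into $C_0$ and $C_0\Theta^4$. The function $(1-\pi)(\Lambda-z)/z$ is bounded, and $z\hat q=\hat\cE'+\hat F'$. So \eqref{res2} and \eqref{res3} control the extra term.

All these multipliers are bounded and holomorphic on $\Real z>\sd$, and hence causal. Plancherel's theorem gives the estimate on $t\le T'$ with the weight $e^{-\sd t}$, and the terms created by the cutoff do not enter. Finally, $\mathfrak m^2e^{2\sd t}$ is nonincreasing, so $\mathfrak m^2$ is a positive superposition of the weights $e^{-2\sd t}\mathbf 1_{t\le T'}$.
\end{proof}

\subsection{The model at the critical line}
For $f$ smooth and compactly supported in $\eta\in\R$, let $\Pi_1f$ be its first-order Taylor polynomial at $\eta=0$. Put
\[
\norm f_{(\gamma)}=\norm{|\eta|^{-\gamma}f}_{L^2(dx\,d\eta/|\eta|)},\qquad\norm f_\natural=\norm{f-\Pi_1f}_{(15/8)}.
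\]

\begin{lemma}\label{lem:mellin}
Suppose $\del_tw+\eta^2w_x-2\varphi_x=f$ and $\del^2\varphi=w+\del g_1+g_0$. Suppose that all these functions are smooth and compactly supported in $\eta$, and that $g_1|_{\eta=0}=0$. Then
\[
\norm{w(t)}_\natural\lesssim\norm{w(t_0)}_\natural+\int_{t_0}^t\norm f_\natural+\norm{\del_xg_1}_{(7/8)}+\norm{\del_xg_0}_{(-1/8)}\,d\tau.
\]
\end{lemma}
\begin{proof}
Fix the mode $k$, and treat the even and odd parts of $w$ in $\eta$ separately. The Mellin transform $\hat w(z)=\int_0^\infty w\,\eta^{-z-1}d\eta$ is meromorphic. Its poles are simple, at the nonnegative integers of the same parity as $w$. On $\Real z=15/8$ it is the transform of $w-\Pi_1w$. The equations give
\[
\del_t\hat w(z)+ik\,\frac{(z-2)(z+1)}{z(z-1)}\,\hat w(z-2)=\hat f(z)+2ik\,\frac{(z-1)\hat g_1(z-1)+\hat g_0(z-2)}{z(z-1)}.
\]
Let $\mathsf m(z)=z/(z+1)$ in the even case, and $\mathsf m(z)=z\cot(\pi z/2)/(z+1)$ in the odd case. In both cases
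\[
\frac{\mathsf m(z-2)}{\mathsf m(z)}=\frac{(z-2)(z+1)}{z(z-1)},
\]
and $|\mathsf m|\sim1$ on $\Real z=15/8$. The zeros of $\mathsf m$ cancel the poles of $\hat w$. So $\mathsf m\hat w$ is holomorphic for $-\frac12<\Real z<2$, and decays rapidly on vertical lines.

Therefore $\mathsf m\hat w$ is the Mellin transform of a function $\tilde w$, and $(\mathsf m\hat w)(z-2)$ is that of $\eta^2\tilde w$. The left side of the equation, multiplied by $\mathsf m$, is the transform of $(\del_t+ik\eta^2)\tilde w$. This free transport preserves $\norm{\cdot}_{(15/8)}$. We conclude by Plancherel's theorem.
\end{proof}

\section{Proof of Main Results}
\subsection{Nonlinear analysis: proof of Theorem \ref{thm:boot}}\label{subsec:nonlinear}
We assume the hypotheses of Theorem~\ref{thm:boot}. Products are estimated by Lemma~\ref{lem:prod}, with one factor in a high norm and the others in low norms. A bound $\eps$ with a spare factor $t^{-\delta}$ in the weight counts as a bound $\varrho$. From \eqref{N2}, \eqref{N3} and \eqref{eqA},
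\begin{equation}\label{hbounds}
\norm{(h,Dh)}_{n^{\theta+\delta}t^{2\theta-1}\ell^{-5/4}}+\norm{t\del_tA}_{n^{\theta+2\delta}t^{3\theta-1}\ell^{-5/4}}+[(h,Dh,t\del_tA)]_{t^{2\theta-1}\ell^{-5/4}}\lesssim\eps.
\end{equation}
Let $\theta'=31\theta/32$.

\begin{lemma}\label{lem:elliptic}
We have
\[
\norm{|\del_x|^{1/2}\del\Psi}_{n^\theta t^{1+\theta'}\ell^{3/4}}+\norm\Psi_{n^\theta t^{1+\theta'}\ell^{7/4}}+\norm{\Psi_x}_{t^{5/2}\ell^{-1/4}}\lesssim\eps.
\]
\end{lemma}
\begin{proof}
Work on a window $[T/2,T]$. Let $r=T^{\theta/8-1/2}$ and $\fw=T\max\{|\eta|,r\}^{5/4}$. Let $Q$ be the supremum over $\alpha$ of the norm of $n^{-\theta}e_{|\alpha|}\fw^{-1}|\del_x|^{1/2}(\del,\del_x)\Gamma^\alpha\Psi$ in $L^2(dx\,d\eta\,dt/t)$. Apply $\Gamma^\alpha$ to \eqref{eqPsi} and test against $\fw^{-2}|\del_x|\Gamma^\alpha\Psi$.

The commutators with a low coefficient have relative size $C_0\lambda+C\eps$, and are absorbed. Those with a high coefficient are $O(\eps^2T^\delta)$. The derivative of $\fw$ is supported where $\beta\gtrsim T^{\theta/4}$, so \eqref{N1} bounds its contribution to $Q$ by $C\eps T^{3\theta/4}$. The right side of \eqref{eqPsi} contributes at most $C\eps^2T^{\theta+\delta}$ to $Q^2$. Hence $Q\lesssim\eps T^{3\theta/4}$. The first bound follows, since $\fw\lesssim T^{1+5\theta/32}\ell^{5/4}$.

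On $|\eta|\le r$, bound $\Gamma^\alpha\Psi$ by its average plus the integral of its derivative. After normalization, these are
\[
O(\eps r^{-1/4}T^\theta)\quad\text{and}\quad O(Tr^{7/4}Q),\qquad\text{both }O(\eps T^{1/8+\theta'}).
\]
On $|\eta|\ge r$, use \eqref{N1} and $\beta\gtrsim T^{\theta/4}$. This gives the second bound. The third follows by testing against $\Gamma^\alpha\Psi$ with no weight.
\end{proof}

\begin{lemma}\label{lem:corev}
For any weight $\fw$ that is independent of $\ell$ and nondecreasing in $n$,
\begin{equation}\label{vrec}
\inn\bv_\fw\le2\inn\bv_\fw^{\le0}+C_0\kappa\inn w_{t^{-1/2}\fw}.
\end{equation}
In particular, $\inn\bv_{n^\theta t^{2\theta-3/8}}\lesssim\eps$. Moreover, $|\sP|\le\eps/4$, and on $[T_0,4T_0]$ all the norms used in this paper are at most $\eps/T_0$.
\end{lemma}
\begin{proof}
By \eqref{corev}, each $\del_\xi$ on $\bv$ can be traded for a $\del_x$ on $\bv$, a lower-order term, or a term in $w$. Each trade gains a factor $C_0\kappa$. This gives \eqref{vrec}. The next claim follows from \eqref{N1}, \eqref{N2} and Lemma~\ref{lem:elliptic}.

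In the core, \eqref{eqH} reads
\begin{equation}\label{coreH}
(Z+\tfrac12\xi\del_\xi-1)H=f:=t^{1/2}\avg{v_1w},\qquad\inn f_{n^\theta t^{2\theta-3/4}}\lesssim\eps^2.
\end{equation}
Let $p_j$ and $f_j$ be the coefficients of $\xi^j$ in the Taylor expansions of $H$ and $f$. Then $Zp_j+(j/2-1)p_j=f_j$. For $j\le2$, \eqref{adapted} says that $p_j(T_*)=0$. Integrating backward gives
\begin{equation}\label{taylorH}
|p_j(t)|\lesssim\eps^2t^{2\theta-3/4},\qquad j=0,1,2.
\end{equation}
By Lemma~\ref{lem:local}, $U(T_0,y)=e^{-\varsigma}(\bar U(y+y_*)-c_*)+o(1)$ in $C^2$ as $\epsilon\to0$. The $2$-jet of this profile at $0$ is a local diffeomorphism in $\sP$. Since $H=t(U-\bar U)$ in the core, we obtain $|\sP|\le C(T_0)\eps^2+o(1)$.

When $\epsilon=0$, the unknowns are $G^s$ functions of $(t,\eta,\sP)$ that vanish at $\sP=0$. By Lemma~\ref{lem:local} and $s<\sigma$, each norm on $[T_0,4T_0]$ is therefore at most $C(T_0)|\sP|+o(1)$. We choose $\eps$, and then $\epsilon$, small.
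\end{proof}

Outside $K_0$, the functions $w$, $H$ and $A'$ depend on neither $t$ nor $x$. So Lemma~\ref{lem:corev} already gives the required bounds for them there.

We say that $\mathcal Q=\sum_{i+j\le2}\del^i\del_x^jQ_{ij}$ is a \emph{remainder of order $p$} if
\[
\norm{Q_{ij}}_{n^pt^{5\theta-1}\ell^{i+j-19/12}}+[Q_{20}]_{t^{4\theta-1}\ell^{1/3}}\lesssim\eps^2.
\]
The quantities $H$, $\ell\del H$, $\ell\Psi_x$, $t^{-1}\del\Psi$ and $t\ell^2\,t\del_tA$ have size $\ell^{3/4}$ in high norm and $\ell^{2/3}$ in low norm, up to the small powers of $n$ and $t$ recorded above. Each term of \eqref{Fdef} contains two of them. Inspecting the terms, we get
\begin{equation}\label{Fstruct}
\cF=-t^{-2}\chi_o\del\del_x(V^2)+\mathcal Q,\qquad\del_t\Delta_A\Psi=\Delta_A\del_t\Psi+\mathcal Q',
\end{equation}
with remainders of order $\theta+2\delta$. For instance, $t^{-1}H\Psi_x$, $t^{-1}hD\Psi$ and $t^{-2}V\Psi_x$ have size $t^{-1}\ell^{5/12}$, and they carry two derivatives.

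\begin{prop}\label{prop:psi}
$\norm{\Psi_x}_{(nt)^\theta\ell^{-1/4}}\lesssim\varrho$.
\end{prop}
\begin{proof}
Consider a window $[T/2,T]$. By Lemmas~\ref{lem:elliptic} and \ref{lem:corev}, we may assume $T\ge4T_0$ and $n\le T^{3/\theta}$. Then $n^\delta\le T^{3\theta^2}$.

Let $\phi(t/T)$ vanish for $t\le T/4$ and equal $1$ for $t\ge T/2$. Multiply \eqref{stream} by $t$ and apply $\Gamma^\alpha$. Since $\Delta_A\Psi$ is supported in the bulk, $\Gamma^\alpha$ commutes with $t\del_t+\beta\del_x$ on it. We use Proposition~\ref{prop:flow} with
\[
\varphi=\phi\Gamma^\alpha\Psi,\quad q=\phi\Gamma^\alpha\Delta_A\Psi,\quad\mathfrak m=e_{|\alpha|},\quad\sd=\delta nT^{-1-\delta},\quad\Theta=T^{8\theta^2}.
\]
Let $P$ be the supremum, over these $\alpha$, of $n^{-\theta}\norm{e_{|\alpha|}\varphi_x}_{L^2(dt/t;X)}$. All terms below are normalized in the same way.

\textit{(i) The commutators} are $\cE=q-\Delta_{\bar A}\varphi$ and $g=\phi t^{-1}\Gamma^\alpha(ta\Psi)-\bar a\varphi$. Write $\del(\mathsf a\del f)=\del^2(\mathsf af)-\del(f\del\mathsf a)$. By \eqref{N3}, a low coefficient $\mathsf a$ has $\mathsf a$ and $\ell^{2/3}\del\mathsf a$ bounded. Such terms, and those from Lemma~\ref{lem:prod}(d), contribute $(C_0\lambda+C\eps)P$. When the coefficient is high, use \eqref{N3}, the low norm of $\Psi_x$, and $\norm\cdot_X\le M\norm\cdot_0$. The contribution is $O(\eps^2Mn^{2\delta}T^\delta)$.

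\textit{(ii) The sources $F$ and $F'$.} Write $\del_t\Psi=t^{-1}(Z+\frac12D)\Psi$. We put $\phi t^{-1}\Gamma^\alpha\Delta_AZ\Psi$ in $\cE'$. By \eqref{Fstruct}, all other terms come from $\mathcal Q$, $\mathcal Q'$, $V^2$, or $t^{-1}\Delta_Af$ with $f=\Psi$ or $f=D\Psi$.

The remainders are harmless, since $t^{-1}\ell^{-19/12}\le t^{-1/3}\ell^{-1/4}$. For $t^{-1}\Delta_Af$, we need $t^{-1}\ell^{-2}f$, which Lemma~\ref{lem:elliptic} controls. The same lemma and \eqref{N4} give
\[
\norm{t^{-2}|\del_x|^{1/2}(V^2)_{\neq}}_{n^\theta t^{\theta'}\ell^{17/12}}\lesssim\eps^2,
\]
which suffices for $F_*$ because $\frac{17}{12}-\frac32>-\frac14$. The commutator with $\chi_o$ is a term $F_{01}$ supported where $\ell\sim1$. Finally, the factor $1+|\del_x|/(T\sd)$ costs $n^\delta T^\delta$, by Lemma~\ref{lem:prod}(a). The total is $O(\eps\Theta^4n^{3\delta}T^{\theta'+\delta})$.

\textit{(iii) The source $\cE'$.} By Lemma~\ref{lem:prod}(a) and \eqref{N1}, $\cE'_x$ has size $O(\eps Mn^\sigma T^{\theta-1})$. It contributes $O(\eps\Theta^{-1/2}n^\delta T^{\theta+\delta})$.

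For small $\lambda$ and $\eps$ we absorb the multiple of $P$, and find
\[
P\lesssim\eps\big(T^{10\theta^2+\delta}+T^{41\theta^2+\theta'+\delta}+T^{\theta-\theta^2+\delta}\big)\lesssim\eps T^{\theta-\delta}.\qedhere
\]
\end{proof}

Near the critical line, the linear term in \eqref{eqw} is as strong as the transport. The next result shows that it is depleted.

\begin{prop}\label{prop:depl}
We have
\begin{equation}\label{depl}
\norm{\Psi_x}_{nt^{1-\delta}\ell^{7/4}}+\inn\bv^{\le0}_{nt^{-\delta-3/8}}+\inn w^{\le2}_{nt^{-\delta-7/8}}+\norm H^B_{n^\theta t^{2\theta-2\delta-3/8}}\lesssim\varrho.
\end{equation}
\end{prop}
\begin{proof}
Let $\mathfrak g=n^{10}t^{-1/1000}$. We claim that
\begin{equation}\label{depl0}
\norm{\Psi_x}_{\mathfrak gt\ell^{7/4}}+\inn\bv^{\le0}_{\mathfrak gt^{-3/8}}+\inn w^{\le2}_{\mathfrak gt^{-7/8}}\lesssim\eps.
\end{equation}
The same bounds are known with $n^\theta t^{2\theta}$ in place of $\mathfrak g$, and with $t^{2\theta}$ for $H$. By H\"older's inequality we may take the geometric mean of the weights, giving \eqref{depl0} the exponent $1/20$, or $\theta/10$ for $H$. This yields \eqref{depl}.

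To prove the claim, write $\phi\preceq\mathfrak a$ if $e_{|\alpha|}\phi/\mathfrak a$ is $O(\eps n^{10}T^{3\theta})$ in $L^2(dt/t)$ on every window $[T/2,T]$. Norms in $x$ are $L^2$ norms.

\textit{Step 1. The mean flow.} By \eqref{taylorH} and $Zp_j=f_j+(1-j/2)p_j$, we have $Z^{\alpha_1}p_j\preceq t^{-3/4}$. The function $H-p_0-p_1\xi-p_2\xi^2$ solves \eqref{coreH} with the Taylor remainder of $f$ on the right. In $L^2(B;|\xi|^{-23/4}d\xi/|\xi|)$ this outgoing transport decays like $t^{-7/16}$. Hence $\norm{\Gamma^\alpha H}_{L^2(B;d\xi)}\preceq t^{-7/16}$. Interpolating with the $H^6_\xi$ bound from Lemma~\ref{lem:corev} gives \eqref{depl0} for $H$. By \eqref{corev}, it also holds for $\avg w$.

\textit{Step 2. The model.} Put $w^\alpha=\Gamma^\alpha w_{\neq}$ and $\psi^\alpha=t^{-1}\Gamma^\alpha(t\psi)$. In the bulk, $\Gamma^\alpha$ commutes with $\del_\xi$. So where $\chi_o=1$,
\[
(t\del_t+\beta\del_x)w^\alpha-2t\psi^\alpha_x=\Gamma^\alpha f,\qquad\del^2\psi^\alpha=w^\alpha+\del g_1^\alpha+g_0^\alpha.
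\]
Here $f$ collects the other terms of \eqref{eqw} or \eqref{corew}, and
\[
g_1^\alpha=t^{1/2}\Gamma^\alpha\big(t^{-1/2}(1-A^2)\del\psi\big),\qquad g_0^\alpha=\Gamma^\alpha(A\,\del A\,\del\psi-\psi_{xx}).
\]
In $O$, the term $f$ has size $\ell^{9/4}$, up to powers of $n$ and $t^{3\theta}$. In the core norm it has size $t^{2\theta-5/4}$. The terms $g_1^\alpha$ and $g_0^\alpha$ have sizes $t^{\theta-1}\ell^{4/3}$ and $t^{\theta-1}\ell^{1/3}$. In the core, $g_1^\alpha=O(|\eta|\sup|\del\psi|)$, with the corresponding derivatives on $\psi$.

Multiply by a fixed even cutoff $\phi(\eta)$ supported where $\chi_o=1$. Each of the three source terms in Lemma~\ref{lem:mellin} is then $\preceq t^{-1}$. Using Lemma~\ref{lem:corev} at $t=T_0$, we get
\[
\norm{\phi w^\alpha}_\natural\preceq1.
\]

\textit{Step 3. The Taylor coefficients.} Write $\Pi_1w^\alpha=q_0+q_1\eta$, and let $r=t^{-1/2+1/80}$. Test $w^\alpha=\del^2\psi^\alpha-\del g_1^\alpha-g_0^\alpha$ against an even and an odd bump function supported in $|\eta|\sim r$. Since $\psi^\alpha$ has size $t^{\theta-2}\ell^{-1/4}$,
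\[
\norm{q_0}+r\norm{q_1}\preceq r^{15/8}+t^{-2}r^{-9/4}+t^{-1}r^{1/3}\lesssim t^{-9/10}.
\]
Let $r'=t^{-1/2+1/200}$. The root mean square of $w^\alpha$ over $|\eta|\le r'$, and also over $B$, is then $\preceq t^{-9/10}$. Interpolating with the $H^4_\xi$ bound from \eqref{N1} gives \eqref{depl0} for $w_{\neq}$.

\textit{Step 4. The stream function.} Integrate the equation for $\del^2\psi^\alpha$ on $|\eta|\le r'$. On that interval,
\[
\sup\norm{\psi^\alpha}+r'\sup\norm{\del\psi^\alpha-g_1^\alpha}\preceq t^{-2}r'^{-1/4}+r'^2t^{-9/10}+t^{-1}r'^{7/3}\lesssim t^{-15/8-1/800}.
\]
The same holds with one more $\del_x$. This gives \eqref{depl0} for $v_1$ and $v_2$, and for $\Psi_x$ on $|\eta|\le r'$. For $|\eta|\ge r'$, use \eqref{N1} and $\beta\ge t^{1/100}$.
\end{proof}

\begin{lemma}\label{lem:corew}
$\inn w_{t^{-7/8}}\lesssim\varrho$.
\end{lemma}
\begin{proof}
Let $I_w=\inn w_{t^{-7/8}}$ and $X=\kappa^me_{m+|\alpha|}t^{7/8}\norm{\del_\xi^m\Gamma^\alpha w}_{L^2(B;dx\,d\xi)}$. In \eqref{corew}, the flow leaves $B$ through $\xi=\pm1$, so the boundary terms have the good sign. The field $\frac12\xi\del_\xi$ and the factor $t^{7/8}$ give the damping $\frac m2-\frac98$. For $m\le2$, add $2X$ to both sides. Then
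\[
t\del_tX+\mathfrak dX\le G,\qquad\mathfrak d=\tfrac1{20}(m+1)+\tfrac12\delta nt^{-\delta}.
\]
The source $G$ has four parts, which we measure in $L^2(dt/t)$ on windows.
\begin{itemize}
\item The added term is $O(\varrho)nt^{-\delta}$, by \eqref{depl}.
\item The commutator of $\del_\xi^m$ with $\xi^2\del_x$ is at most $C_0\kappa mI_w$.
\item The right side of \eqref{corew} is at most $(1+nt^{-\delta})(C\varrho+C_0\kappa I_w)$, by \eqref{vrec} and \eqref{depl}.
\item The nonlinear commutator is $O(\eps^2)nt^{2\theta-3/8}$, by Lemmas~\ref{lem:prod} and \ref{lem:corev}.
\end{itemize}
The divergence of the nonlinear drift is $O(\eps t^{-1/3})$, and has been absorbed in $\mathfrak d$. Now $\mathfrak d\ge1/20$, and $\mathfrak d$ changes by a bounded factor on each window. Duhamel's formula and Young's inequality bound $X$ on windows by $X(T_0)$ and $G/\mathfrak d$. Hence $I_w\le C\varrho+C_0\kappa I_w$, and we take $\kappa$ small.
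\end{proof}

The two terms in $\Phi=\eta\Psi_x+D\Psi/(2t\eta)$ do not decay separately. To see their cancellation, we introduce on $O$
\[
\cV=V_x+\frac{t\,w_{\neq}}{2A\eta}.
\]
From \eqref{eqPsi} and the definition of $Y$,
\begin{align}
\del\cV&=\frac t{A\eta^2}Yw_{\neq}+\frac t2\,\del\Big(\frac1{A\eta}\Big)w_{\neq}-\frac{\Psi_{xxx}}A,\label{dV}\\
\del_x(V^2)&=\del(2A\Psi\cV)-2\Psi\,\del(A\cV)-\frac{\del(V^2)}{2t\eta}-\frac{\del\Psi\,\Psi_{xx}}{t\eta}.\label{null}
\end{align}
So $\cV$ and $\ell\del\cV$ have size $n^4t^{1+\theta}\ell^{3/4}$ in high norm. They have size $t\ell^{2/3}$ in low norm, apart from two extra $x$-derivatives in $\Psi_{xxx}$, which Lemma~\ref{lem:prod}(b) allows. By \eqref{Fstruct} and \eqref{null}, the whole of $\cF$ is a remainder of order $5$ on $O$.

\begin{lemma}\label{lem:Phi}
$\norm\Phi_{n^{10}t^{-1/9}\ell^{1/2}}+[\Phi]_{t^{-1/12}\ell^{1/2}}\lesssim\varrho$. Moreover, $\norm\Phi_{nt^{-\delta}}\lesssim\varrho$.
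\end{lemma}
\begin{proof}
In $B$ we have $\Phi=\xi v_1+v_2/2$, and Lemma~\ref{lem:corev} applies. Outside $B$, put
\[
f=\chi_i\eta^{-2},\qquad g=(\del_t-2t^{-1})\Psi,\qquad\Phi^\flat=\chi_i\Psi_x+fg.
\]
Then $\Phi^\flat$ vanishes at the walls, and $\Phi=\eta\Phi^\flat-\eta\beta^{-1}(Z-2)\Psi$ for $\beta\ge1$. By \eqref{stream},
\[
(\Delta_A-a\eta^{-2})\Phi^\flat=f\cF+[\Delta_A,\chi_i]\Psi_x+\big([\Delta_A,f]-af\eta^{-2}\big)g.
\]
Use $[\Delta_A,f]g=2\del(A\,\del f\,g)-\del(A\del f)g$ and $tg=(Z-2+\frac12D)\Psi$. In the term containing $DA\,\del\Psi$, substitute $DA=2t\del_tA-2ZA$. The part with $t\del_tA$ is $f$ times a remainder, up to background factors. In all other terms, move the derivatives off $\Psi$. The right side becomes
\[
\del^2G_2+\del(\eta^{-1}G_1)+\eta^{-2}G_0,\qquad\norm{G_i}_{n^8t^{5\theta-1}\ell^{-9/4}}\lesssim\eps,
\]
with $G_i$ supported in $O$. Note that $t^{-1}\ell^{-9/4}\le t^{-1/8}\ell^{-1/2}$, and that the weight $\ell^{-1/2}$ corresponds to unweighted $L^2(d\eta)$.

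The function $G_2$ is $fQ_{20}$ plus $t^{-1}A\zeta\,\del f\,\Psi$, and vanishes at the walls. By Lemma~\ref{lem:prod}(e), $\Psi$ and $Z\Psi$ are $O(\eps)$ in low norm for the weight $t^{\theta+1/2}\ell^{3/4}$. Hence
\[
[G_2]_{t^{-1/12}\ell^{-1/2}}+[\beta^{-1}(Z-2)\Psi]^O_{t^{-1/12}\ell^{-1/2}}\lesssim\varrho.
\]
The function $\Phi'=\Phi^\flat-G_2/A$ solves an equation of the same form with $G_2=0$, and it vanishes near $\eta=0$. Apply Theorem~\ref{thm:lap} to $\Gamma^\alpha\Phi'$ with $d'=1$, and let $c\to0$. The commutators with low coefficients have relative size $C_0\lambda+C\eps$ from $\norm\cdot_1$ to $\norm\cdot_{-1}$, and are absorbed. For those with high coefficients, write them in the same form as the right side, using \eqref{N3} and the low norms of $\Psi_x$ and $\del\Psi$ after separating the following cases. If $|\alpha|=0$ there are none. If $|\alpha|\ge1$, we place the coefficient in $L^\infty$ by Lemma~\ref{lem:prod}(e), at the cost of a power of $j$ when it carries $j$ derivatives, and place $\Phi'$ in $L^2$ on the window. In Leibniz's formula the factor on $\Phi'$ then carries $|\alpha|-j<|\alpha|/2$ derivatives, and the binomial coefficient gains $2^{-\delta(|\alpha|-j)}$. The sum is therefore bounded by $C\eps n^5$ times the supremum of the normalized norms of $\Gamma^{\alpha'}\Phi'$ with the factor $2^{-\delta|\alpha'|/2}$, and so by $C\eps n^{9}$ times $\sup_{\alpha'}n'^{-9}e_{|\alpha'|}\norm{\Gamma^{\alpha'}\Phi'}_1$, where $n'=|\alpha'|+1$. The factor $t^\delta\ell^{2/3}$ in \eqref{N3} is not needed here: Lemma~\ref{lem:transport}, applied to $A'$ in step (ii) of the proof below, does not use the present lemma, and gives
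\begin{equation}\label{Alossless}
\norm{A'}_{n\ell^{2/3}}+\norm{\del A'}_{n^3\ell^{-1/3}}\lesssim\varrho.
\end{equation}
These terms are thus absorbed as well. Since $\ell\varkappa\lesssim k$, we obtain
\[
\norm{\Phi'}_{n^{10}t^{-1/9}\ell^{-1/2}}+\norm{\del\Phi'}_{n^{11}t^{-1/9}\ell^{-3/2}}\lesssim\varrho.
\]
Lemma~\ref{lem:prod}(e) now gives the first claim. Also $\norm\Phi_{(nt)^\theta}\lesssim\eps$, by \eqref{N1} and Lemma~\ref{lem:elliptic}. A geometric mean gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boot}]
We apply Lemma~\ref{lem:transport} three times. The initial values are small by Lemma~\ref{lem:corev}. Steps (i) and (ii) do not use Lemma~\ref{lem:Phi}.

\textit{(i) The function $H$.} Take $\fu=n^{\theta-1}t^{2\theta-\delta}\ell^{3/4}$, $b_1=h$ and $b_2=0$. The source $\avg{\Psi_xw}$ is $O(\eps^2)$ for the weight $n^\theta t^{\theta+\delta}\ell^{3/4}$. The term $\Hi(h,DH)$ gains a factor $t^{-1/4}$, by \eqref{hbounds}. The core term is controlled by \eqref{depl}. In $B$, $\del H$ is controlled by \eqref{corev} and Lemma~\ref{lem:corew}. So the high norms in \eqref{N2} are $O(\varrho)$.

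\textit{(ii) The function $A'$.} It vanishes in $B$, and it solves \eqref{eqA} with the extra source $-\frac12hD\bar A$. Take $\fu=n^{\theta+\delta-1}\ell^{2/3}$. The hypotheses follow from \eqref{hbounds} and $t^{-1}\ell^{-5/4}\le t^{-1/24}\ell^{2/3}$. So the high norms in \eqref{N3} are $O(\varrho)$, and \eqref{Alossless} holds.

\textit{(iii) The function $\chi_iw$.} Take $\fu=\ell^{7/4}$. The low bounds for $b_1$ and $b_2$ follow from \eqref{hbounds} and \eqref{N4}. The bound for $Yb_1$ uses
\[
Y\Big(\frac{\Psi_x}{t\eta}\Big)=\Phi_x-\frac{\Psi_x}{2t\eta}\qquad\text{in the bulk}.
\]
In high norm, $b_1$ has size $n^{\theta+\delta}t^{2\theta-1}\ell^{-5/4}$. With the low norm of $Yw$, this controls $\Hi(b_1,Yw)$. Lemma~\ref{lem:Phi} controls $\Hi(b_2,w_x)$.

The source $t^{-1}\Psi_x$, the commutator with $\chi_i$ and the core term are controlled by \eqref{depl}. The source $hD\bar g$ has size $t^{2\theta-1}\ell^{3/4}\le t^{2\theta-1/2}\ell^{7/4}$. Together with Proposition~\ref{prop:psi} and Lemma~\ref{lem:corew}, this bounds \eqref{N1} by $C\varrho$. It also gives
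\begin{equation}\label{wlossless}
\norm w_{n\ell^{7/4}}+\norm{Yw}^O_{n^3\ell^{7/4}}\lesssim\varrho.
\end{equation}

\textit{(iv) The low norms.} Lemma~\ref{lem:prod}(e), with (i), \eqref{Alossless} and \eqref{wlossless}, bounds the low norms of $w$, $H$, $A'$ and their $Z$-derivatives by $C\varrho$. In $B$, the low norms of $w$ and $\del H$ follow from Lemma~\ref{lem:corew}. Those of $\Psi_x$ and $\del\Psi_x$ follow there from Lemma~\ref{lem:corev}, because $2\theta-\frac38<-\frac13-\delta$.

In $O$, \eqref{dV}, \eqref{Alossless} and \eqref{wlossless} give $\norm{\del\cV}_{n^4t\ell^{-1/3}}\lesssim\varrho$. Write
\[
\cV=\del(A\Psi_x)-\Psi_x\del A+\frac{t\,w_{\neq}}{2A\eta},
\]
and average over intervals of length comparable to $\ell$. Since $t^\theta\ell^{-5/4}\le t^{\theta-1/24}\,t\ell^{2/3}$, we get $\norm\cV_{n^4t\ell^{2/3}}\lesssim\varrho$. Hence $[\cV]_{t\ell^{2/3}}\lesssim\varrho$, and so $[\del\Psi_x]_{t\ell^{2/3}}\lesssim\varrho$.

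Next, $\Psi_x=\Phi/\eta-D\Psi/(2\beta)$, and Lemma~\ref{lem:Phi} gives $[\Psi_x]_{\ell^{-1/3}}\lesssim\varrho$. Finally, solve \eqref{eqw}, \eqref{eqH} and \eqref{eqA} for $Yw$, $DH$ and $DA'$. This bounds the remaining low norms.

Thus $\cN\lesssim\varrho$, and so $\cN\le\eps/4$. Lemma~\ref{lem:corev} gives $|\sP|\le\eps/4$.
\end{proof}

\subsection{Recovering the original coordinates}\label{subsec:recover}
\begin{proof}[Proof of the Main Theorem]
\textit{Global bounds.} Let $T$ be a time for the original solution. If its mean flow at time $T$ has a nondegenerate critical point $y_*$, let $c_*$ be the critical value and $2e^\varsigma$ the second derivative. Then $\sP$ is adapted to $T_*=e^\varsigma T$.

Consider the set of $T\ge5T_0$ for which the hypotheses of Theorem~\ref{thm:boot} hold with such a $\sP$. It contains $5T_0$, by Lemma~\ref{lem:local}. It is closed, by compactness of the set of parameters and continuity of the norms.

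It is also open. The critical point persists, and Theorem~\ref{thm:boot} improves the bounds. By \eqref{N3}, $A$ is close to $\bar A$. By \eqref{N4}, the vertical velocity is $O(\eps t^{-2})$ near $\del K_0$, so $\nabla\omega$ stays inside $\T\times\operatorname{int}K_0$.

So the bounds hold for all $T$. Let $T\to\infty$ along a sequence for which $\sP$ converges. With the limiting parameters, $\cN\le\eps$ on every interval $[T_0,T_*]$. Let $y_\infty$ be the limit of $y_*$.

\textit{Damping and depletion.} Since $|\eta|\sim|y|$, \eqref{N4} gives
\[
|\psi_x|\lesssim\eps t^{-2}\ell^{-1/3},\qquad|\psi_y|\lesssim\eps t^{-1},\qquad|\omega_{\neq}|\lesssim\eps\ell^{7/4}.
\]
We claim that
\begin{equation}\label{Udot}
t^2|\del_tU|=|\avg{\Psi_xw}|\lesssim\eps t^{-1/12}.
\end{equation}
In $B$ this is immediate, and outside the bulk the left side is zero. In the rest of $O$, the definitions give
\[
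\avg{\Psi_xw}=\eta^{-1}\avg{\Phi w}-t^{-2}\avg{V\cV}.
\]
The first term is $O(\eps t^{-1/12})$. For the second, \eqref{eqPsi} and \eqref{dV} give
\[
\cV=\del\Big(A\Psi_x+\frac V{2t\eta}\Big)+O(\eps\ell^{-4/3}),\qquad\del\cV=O(\eps t\ell^{-1/3}),
\]
and the expression in parentheses is $O(\eps\ell^{-1/3})$. Averaging over intervals of length $t^{-1/2}$ yields $|\cV|\lesssim\eps t^{1/2}\ell^{-1/3}$. This proves \eqref{Udot}. Hence $U$ has a limit $U_\infty$, and $|U-U_\infty|\lesssim\eps t^{-13/12}$.

\textit{Scattering.} Let $F(t,x,y)=\omega(t,x+tU_\infty(y),y)$. Then
\[
\del_tF=(U_\infty-U)\omega_x-(\psi_y\omega_x-\psi_x\omega_y),
\]
with the right side evaluated at the shifted point. In $O$, the computation leading to \eqref{eqw} gives
\[
t(\psi_y\omega_x-\psi_x\omega_y)=\chi_o\Big(2A\Phi w_x-\frac{2A\Psi_x}{t\eta}Yw-(2+A\bar g')\frac{\Psi_x}t\Big)=O(\eps t^{-1/12}).
\]
In $B$, the same quantity is $O(\eps t^{2\theta-7/8})$, by \eqref{corew}. So $|\del_tF|\lesssim\eps t^{-13/12}$, and $F$ converges uniformly to some $F_\infty$ at the rate $t^{-1/12}$.

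Since $\avg F=U_y$, we get $U_\infty\in C^1$ and $U_\infty'=\avg{F_\infty}$. The vorticity is bounded and the velocity converges uniformly, so $\omega\rightharpoonup U_\infty'$.

Lemma~\ref{lem:local} covers the times $t\le T_0$. Undoing the change of parameters only changes the constants. Since $\eps$ may be taken as small as we like, the theorem follows.
\end{proof}

\end{document}
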